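# The second term in the singular Riemann–Roch formula, and the K-energy of finite energy rays

Claude

*Autonomous unpublished manuscript*

**Abstract.** Darvas and Xia found the leading term of $h^0(X,L^k\otimes\mathcal I(k\varphi))$ for an arbitrary psh metric $\varphi$, and of its integral along the Legendre transform of a finite energy geodesic ray. We find the next term in both cases. For a metric, the error is $O(k^{n-1})$ exactly when an entropy of the singularity is finite, and we then compute it. For a ray, the next term is given by the non-Archimedean Mabuchi functional. We also obtain a two-term Riemann–Roch formula, with error $O(k^{n-2})$, for every big line bundle.

## 1. Introduction

Let $X$ be a smooth complex projective variety of dimension $n\ge1$. Let $L,T$ be line bundles, written additively, and let $\varphi$ be a psh metric on $L$. Put
$$h_k(T,\varphi)=h^0\big(X,(T+kL)\otimes\mathcal I(k\varphi)\big).$$

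### Known results

For ample $L$, Darvas and Xia [DX1, Theorem 1.4] proved
$$h_k(T,\varphi)=\frac{\operatorname{vol}(\varphi)}{n!}k^n+o(k^n). \tag{1.1}$$
Here $\operatorname{vol}(\varphi)$ is the non-pluripolar mass of the $\mathcal I$-model envelope of $\varphi$. It is at least the mass of $\varphi$. In positive mass, the two agree exactly on the closure $\overline{\mathcal Z}$ of the algebraic singularity types. They later proved (1.1) for all pseudoeffective line bundles on compact Kähler manifolds ([DX2, Theorem 1.1]; see also [X2, Theorem 7.4.1]). Positive volume forces projectivity.

Now let $L$ be ample, $V=L^n$, and let $\omega\in c_1(L)$ be Kähler. For a finite energy geodesic ray $r$ with $r_0=0$ and $\sup_Xr_t=0$, put
$$\hat r_\tau=\inf_{t>0}(r_t-t\tau),\qquad \mathcal L_k^T(r)=\int_{-\infty}^0\Big(\frac{h_k(T,\hat r_\tau)}{h^0(X,T+kL)}-1\Big)\,d\tau .$$
Let $U$ be the non-Archimedean potential of $r$. By [DX1, Theorems 1.1 and 1.2], $\mathcal L_k^T(r)$ tends to the non-Archimedean energy $\mathbf E(U)$. This is at least the Monge–Ampère slope $\mathrm I\{r\}$, with equality exactly on the closure $\overline{\mathcal T}$ of the test configurations.

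To my knowledge, these first-order statements are the best known for general metrics and rays. Second terms are classical for analytic singularities and for test configurations, where one applies Riemann–Roch on a single model.

### New results

For a prime divisor $F$ over $X$, let $\nu_F=\nu_F(\varphi)$ be the generic Lelong number along $F$. The metric defines a nef b-divisor $P=L-\sum\nu_FF$ with $P^n=\operatorname{vol}(\varphi)$. Its intersection numbers are constructed in §2. Let $Y$ run over smooth birational models of $X$, and write $F_Y$ for $F$ as a divisor on a model containing it. Set
$$m(F)=\inf_YF_Y\cdot P^{n-1},\qquad \kappa=\sup_YK_{Y/X}\cdot P^{n-1},\qquad \sigma=\sum_{\nu_F>0}m(F),$$
$$\operatorname{Ent}(\varphi)=\kappa+\sigma\in[0,\infty].$$
This is a variant of an entropy introduced by Xia [X1]. Braces denote fractional parts.

**Theorem A.** *Suppose $\operatorname{vol}(\varphi)>0$, and define $R_k$ by*
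$$h_k(T,\varphi)=\frac{\operatorname{vol}(\varphi)}{n!}k^n+\frac{R_k}{(n-1)!}k^{n-1}.$$

1. *$R_k\ge-C$ for all $k\geq1$, where $C$ depends only on $X,L,T$.*
2. *If $\operatorname{Ent}(\varphi)<\infty$, then*
$$R_k=\Big(T-\frac{K_X}2\Big)\cdot P^{n-1}+\frac\kappa2+\sum_F\{k\nu_F\}\,m(F)+o(1).$$
3. *If $\operatorname{Ent}(\varphi)=\infty$, then $(R_1+\dots+R_k)/k\to+\infty$.*

In particular, take $u\in\mathrm{PSH}(X,\omega)$ of positive mass. Then $h_k(T,u)=\frac{k^n}{n!}\int_X\omega_u^n+O(k^{n-1})$ if and only if $[u]\in\overline{\mathcal Z}$ and $\operatorname{Ent}(u)<\infty$.

**Theorem B.** *For every big line bundle $L$,*
$$h^0(X,kL)=\frac{\operatorname{vol}(L)}{n!}k^n-\frac{K_X\cdot\langle L^{n-1}\rangle}{2(n-1)!}k^{n-1}+O(k^{n-2}),$$
*where $\langle L^{n-1}\rangle$ is the positive intersection product.*

Li [Li2, §4] named $K_X\cdot\langle L^{n-1}\rangle$ the first Riemann–Roch coefficient. He doubted that it governs $h^0(kL)$ in general, because of an example in [CS]; see Remark 4.4.

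For rays we use the following non-Archimedean functionals, in the notation of [BJ1]. Here $a_X$ is the log discrepancy and $\operatorname{MA}(U)$ has mass one:
$$\mathbf E(U)=\frac{(L,U)^{n+1}}{(n+1)V},\qquad \mathbf E^\alpha(U)=\frac{(\alpha,0)\cdot(L,U)^n}V,\qquad \mathbf J^\alpha=\mathbf E^\alpha-\frac{n\,\alpha\cdot L^{n-1}}V\,\mathbf E,$$
$$\mathbf H(U)=\int a_X\operatorname{MA}(U),\qquad \mathbf M=\mathbf H+\mathbf J^{K_X}.$$
Thus $\mathbf M$ is the non-Archimedean Mabuchi functional.

**Theorem C.** *For every finite energy ray $r$ as above,*
$$\lim_{k\to\infty}k\big(\mathcal L_k^T(r)-\mathbf E(U)\big)=\tfrac12\mathbf M(U)+\mathbf J^{T-K_X}(U)\in(-\infty,+\infty].$$
*Moreover $\mathbf H(U)=\frac nV\int_{-\infty}^0\operatorname{Ent}(\hat r_\tau)\,d\tau$. There are also constants $C,k_0$, independent of $r$, such that $\mathcal L_k^T(r)\ge(1+C/k)\,\mathbf E(U)$ for $k\ge k_0$.*

The slope of the Mabuchi K-energy $\mathcal M$ along $r$ is $+\infty$ if $r\notin\overline{\mathcal T}$ [Li1]. It equals $\mathbf M(U)$ if $r\in\overline{\mathcal T}$, by work of Boucksom–Jonsson and Darvas–Zhang (see [BJ2], [DZ1], and also [Tr]). Hence the defect in the inequality of [DX1, Theorem 1.1] computes this slope.

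**Corollary D.** *For every such ray,*
$$\lim_{k\to\infty}2k\big(\mathcal L_k^{K_X}(r)-\mathrm I\{r\}\big)=\lim_{t\to\infty}\frac{\mathcal M(r_t)}t .$$

The main new tool is a Riemann–Roch inequality for multiplier ideals whose constants do not depend on the ideal (Proposition 3.2). It is proved by reduction modulo $p$. It borrows Arapura's passage from regularity to Frobenius vanishing [Ar], and the trace argument that places test ideals inside multiplier ideals [HY].

## 2. Preliminaries

A *model* is a smooth projective variety with a birational morphism to $X$. Divisors and classes on models are identified with their pullbacks to higher models. A *Cartier b-divisor* is an $\mathbb R$-divisor on some model. A nonzero ideal $\mathfrak a$ defines one, denoted $\operatorname{div}\mathfrak a$. Between classes, $\le$ is the pseudoeffective order.

We write $a_Y(F)$ for the log discrepancy over $Y$. Then
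$$a_Y(F)\le a_X(F)=a_Y(F)+\operatorname{ord}_FK_{Y/X}\le C_Y\,a_Y(F).$$
Multiplier ideals are defined by integrability of $|f|^2e^{-\varphi}$, and $\log|z|^2$ has Lelong number $1$.

We use the following standard facts.

**(F1)** On a model $Y$, we have $\nu_F-a_Y(F)<\operatorname{ord}_F\mathcal I_Y(\varphi)\le\nu_F$. Conversely, $f\in\mathcal I_Y(\varphi)$ if for some $c>1$ we have $\operatorname{ord}_Ff+a_Y(F)\ge c\nu_F$ for all $F$ whose centre meets the domain of $f$ [BFJ1]. Also $\mathcal I_Y(c\varphi)=\mathcal I_Y(\varphi)$ for $c>1$ close to $1$ [GZ].

**(F2)** ([La, Chapter 9].) An *ideal divisor* on $Y$ is a finite sum $D=\sum c_i\operatorname{div}\mathfrak a_i$ with $c_i\ge0$. On a log resolution $\mu:Z\to Y$, its multiplier ideal is $\mathcal J(D)=\mu_*\mathcal O(K_{Z/Y}-\lfloor D\rfloor)$. It commutes with smooth pullback and with restriction to general very ample divisors. If $B-K_Y-D$ is the sum of a nef class and an ample class on $Y$, then $B\otimes\mathcal J(D)$ has no higher cohomology.

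If $F_1,\dots,F_s\subset Y$ are smooth and disjoint with $\operatorname{ord}_{F_i}D=0$, the adjoint ideal fits in an exact sequence
$$0\to\mathcal J\big(D+\textstyle\sum F_i\big)\to\operatorname{Adj}(D)\to\bigoplus_i\mathcal J(F_i,D|_{F_i})\to0 .$$
It satisfies $\operatorname{Adj}(D)\subset\mathcal J(D+\sum x_iF_i)$ for $0\le x_i<1$. Real coefficients are harmless, since slightly increasing the $c_i$ changes none of these ideals.

**(F3)** If $N$ is nef and $\xi$ is pseudoeffective, the Khovanskii–Teissier inequality gives $\operatorname{vol}(\xi)^{1/n}(N^n)^{(n-1)/n}\le\xi\cdot N^{n-1}$.

**(F4)** Let $N\le H$ be nef, with $H$ nef and big and $H\pm\alpha$ nef. Then $\operatorname{vol}(N+t\alpha)\ge N^n+nt\,\alpha\cdot N^{n-1}-Ct^2$ for $|t|\le1$, where $C$ depends only on $n$ and $H^n$ [BFJ2, Corollary 3.4].

**(F5)** If $M\le N$ are nef, then $N^d-M^d=(N-M)\sum N^iM^{d-1-i}$ is a limit of classes of effective cycles. For any such limit $\xi$ of codimension $d$, and for $\beta\in H^{2n-2d}(Y,\mathbb R)$ and $H$ ample on $Y$, we have $|\xi\cdot\beta|\le C_{\beta,H}\,\xi\cdot H^{n-d}$. To see this, represent $\beta$ by a smooth form.

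### The b-divisor of a metric

This is the intersection theory of [DF] and [X1], in the form we need. A *regularization* of $\varphi$ consists of effective Cartier b-divisors $E_j$, positive numbers $\epsilon_j\to0$, and an ample class $H$ on a fixed model, such that
$$0\le\nu_F-\operatorname{ord}_FE_j\le\epsilon_ja_X(F)\ \text{ for all }F,\qquad P_j:=L+\epsilon_jH-E_j\ \text{ is nef}.$$
On any model $Y$, the divisors $E_j=\frac1j\operatorname{div}\mathcal I_Y(j\varphi)$ form a regularization, which we call *standard*. This follows from (F1), Nadel vanishing and Castelnuovo–Mumford regularity.

**Lemma 2.1.** *For every class $\beta$ of degree $2n-2d$ on a model, the limit $P^d\cdot\beta:=\lim_jP_j^d\cdot\beta$ exists and is independent of the regularization. Moreover $P_j\cdot P^{n-1}\to P^n$. For $H$ ample on a model, $(P^d\cdot H^{n-d})^{1/d}$ is concave in $\varphi$ and nonincreasing in the numbers $\nu_F$.*

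*Proof.* Let $E'_j$ regularize a metric $\varphi'$ with $\nu_F(\varphi')\ge\nu_F(\varphi)$ for all $F$. Fix $i$, and a model $Z$ carrying $E_i$ and both auxiliary ample classes. By the negativity lemma, $E'_j$ dominates the pullback of its pushforward to $Z$. Along each of the finitely many components $F$ of $E_i$, we have $\operatorname{ord}_FE'_j\ge\operatorname{ord}_FE_i-o(1)$. Hence
$$P'_j\le P_i+\delta_jH_i,\qquad\delta_j\to0,$$
with $H_i$ ample on $Z$. Thus $\limsup_j(P'_j)^d\cdot H^{n-d}\le P_i^d\cdot H^{n-d}$ for every $i$.

Taking $\varphi'=\varphi$ gives existence and independence for $\beta=H^{n-d}$. General $\beta$ follows from (F5), applied to $(P_i+\delta_jH_i)^d-(P'_j)^d$. The same comparison gives monotonicity and $P^n\le P_i\cdot P^{n-1}\le P_i^n$. Convex combinations of regularizations regularize convex combinations of metrics. Concavity therefore follows from the Brunn–Minkowski inequality for nef classes. ∎

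The numbers $P^d\cdot\beta$ are bounded independently of $\varphi$, and $P^{n-1}$ is nonnegative on effective divisors. So as $Y$ grows, $F_Y\cdot P^{n-1}$ decreases and $K_{Y/X}\cdot P^{n-1}$ increases. Put
$$\eta_Y=\kappa-K_{Y/X}\cdot P^{n-1},\qquad S_k=\sum_F\{k\nu_F\}m(F)\le\sigma .$$

**Lemma 2.2.** *Fix $k$, $Y$, and a regularization by ideal divisors on $Y$. If $c>k$ is close to $k$ and $j\ge j(c)$, then $\mathcal J(cE_j)=\mathcal I_Y(k\varphi)$.*

*Proof.* The ideal $\mathcal J(cE_j)$ is defined by the inequalities $\operatorname{ord}_Ff+a_Y(F)>c\operatorname{ord}_FE_j$. It therefore contains $\mathcal I_Y(c\varphi)=\mathcal I_Y(k\varphi)$. Conversely, these inequalities imply $(1+cC_Y\epsilon_j)(\operatorname{ord}_Ff+a_Y(F))\ge c\nu_F$, and (F1) applies for large $j$. ∎

**Lemma 2.3.** *Let $G$ be a Cartier b-divisor. Suppose $\operatorname{ord}_FG\le a_Y(F)$ for $F$ exceptional over $Y$, and $\operatorname{ord}_FG\le g_F$ for $F\subset Y$, where $g_F\ge0$. Then*
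$$G\cdot P^{n-1}\le\sum_{F\subset Y}g_Fm(F)+2\eta_Y .$$

*Proof.* For exceptional $F$ we have $a_Y(F)\le2(a_Y(F)-1)$. So on every high model $Z$, we have $G\le\sum g_FF_Z+2K_{Z/Y}$. The sum runs over the finitely many $F\subset Y$ that occur in $G$. Intersect with $P^{n-1}$ and let $Z$ grow. ∎

**Lemma 2.4.** *For ideals $\mathcal I'\subset\mathcal I$, the number $h^0(B\otimes\mathcal I)-h^0(B\otimes\mathcal I')$ does not decrease when a globally generated line bundle is added to $B$.*

*Proof.* A general section of that bundle is a nonzerodivisor on $\mathcal O/\mathcal I'$. Multiplication by it is injective on the quotient of the two spaces of sections. ∎

Taking $\mathcal I'=\mathcal I(-H)$ with $H$ very ample, and dropping $\varphi$ from the notation, we get
$$h_k(T+H)-h_k(T)\le h_k(T+2H)-h_k(T+H). \tag{2.1}$$

## 3. A uniform Riemann–Roch inequality

Let $W$ be smooth and projective of dimension $d\ge1$. Call a line bundle $A$ on $W$ *large* if $A=(d^2+d+1)H$, with $H$ very ample and $H-K_W$ ample.

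**Proposition 3.1.** *Let $A$ be large, $B$ a line bundle, and $D$ an ideal divisor on $W$ with $B-A-D$ nef. Put $M=B-D$ and $N=B-\operatorname{div}\mathcal J(D)$. Then $M\le N$ are nef, and*
$$M^d\le d!\int_W\operatorname{ch}\big(B\otimes\mathcal J(D)\big)\le N^d .$$

*Proof.* Write $\mathcal J=\mathcal J(D)$, $\mathcal F=B\otimes\mathcal J$ and $\mathcal O(1)=H$. By Nadel vanishing, $\mathcal F(-d^2)$ is $0$-regular. In particular $N$ is globally generated. The inequality $M\le N$ follows from (F1).

*Step 1: a resolution.* By Kodaira vanishing, $\mathcal O_W$ is $(d+1)$-regular. If $\mathcal G$ is $0$-regular, the kernel of $H^0(\mathcal G)\otimes\mathcal O_W\to\mathcal G$ is therefore $(d+1)$-regular. This uses the long exact sequence and Mumford's surjectivity of multiplication maps. Iterating gives an exact sequence
$$0\to\mathcal K\to\mathcal E_{d-1}\to\dots\to\mathcal E_0\to\mathcal F\to0. \tag{3.1}$$
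Here $\mathcal E_i$ is a sum of copies of the ample bundle $\mathcal O(d^2-i(d+1))$, and $\mathcal K$ is locally free.

*Step 2: reduction modulo $p$.* Choose a log resolution $\mu:Z\to W$ of $D$ and $\mathcal J$. Spread all the data out over a finitely generated $\mathbb Z$-algebra, and pass to a general geometric closed fibre, of characteristic $p$. We keep the same notation. The following are preserved: smoothness, exactness of (3.1), Chern numbers, global generation of $N$, and the identities
$$\mathcal J=\mu_*\mathcal O(K_{Z/W}-\lfloor D\rfloor),\qquad \mathcal J\mathcal O_Z=\mathcal O_Z(N-B).$$

Let $q$ be a power of $p$, and let $\Phi$ be the $q$-th power Frobenius of $W$. It is flat, and $\Phi^*\mathcal F=qB\otimes\mathcal J^{[q]}$. For large $q$, the sheaves $\Phi^*\mathcal E_i$ have no higher cohomology. So $H^i(\Phi^*\mathcal F)=H^{i+d}(\Phi^*\mathcal K)=0$ for $i>0$. Since $\Phi^*$ multiplies $\operatorname{ch}_i$ by $q^i$, Riemann–Roch gives
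$$h^0(qB\otimes\mathcal J^{[q]})=q^d\int_W\operatorname{ch}\mathcal F+O(q^{d-1}). \tag{3.2}$$

*Step 3: two inclusions.* We claim that
$$\mu_*\mathcal O(-q\lfloor D\rfloor)\subset\mathcal J^{[q]}\subset\mathcal J^q. \tag{3.3}$$
The second inclusion is clear. For the first, take local coordinates $x$. Write a section of the left side as $f=\sum_\lambda f_\lambda^qx^\lambda$, with $0\le\lambda_i<q$.

The trace of Frobenius (the iterated Cartier operator) acts on rational $d$-forms. It depends only on the function field, preserves regular forms on smooth varieties, and satisfies $\operatorname{Tr}(g^q\theta)=g\operatorname{Tr}\theta$. In coordinates,
$$f_\lambda\,dx=\operatorname{Tr}\Big(f\prod_ix_i^{q-1-\lambda_i}\,dx\Big).$$
On $Z$, the argument of $\operatorname{Tr}$ vanishes along $q\lfloor D\rfloor$. Hence $f_\lambda\,dx$ vanishes along $\lfloor D\rfloor$. This means $f_\lambda\in\mathcal J$, which proves (3.3).

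*Step 4: conclusion.* By (3.3),
$$h^0\big(Z,q(B-\lfloor D\rfloor)\big)\le h^0(qB\otimes\mathcal J^{[q]})\le h^0(Z,qN).$$
The right side is $q^dN^d/d!+o(q^d)$. By semicontinuity, the left side is at least its value in characteristic zero. There $\operatorname{vol}(B-\lfloor D\rfloor)\ge M^d$. Divide by $q^d$ and use (3.2). ∎

**Proposition 3.2.** *Let $Y$ be smooth and projective of dimension $n$, with a large bundle $A$ and a line bundle $T$. There is $C=C(Y,A,T)$ such that, for all $B,D$ as in Proposition 3.1,*
$$\Big|\chi\big((T+B)\otimes\mathcal J(D)\big)-\int e^{T+M}\operatorname{Td}(Y)-\rho\Big|\le C\Delta,\qquad \Delta=\sum_{i=1}^{n-1}(N^i-M^i)\cdot A^{n-i}.$$
*Here $\rho=\int_Y\operatorname{ch}(B\otimes\mathcal J(D))-M^n/n!$ is independent of $T$, and $0\le n!\,\rho\le N^n-M^n$.*

*Proof.* The bounds on $\rho$ are Proposition 3.1. Let $\varepsilon_d$ be the codimension $d$ part of $\operatorname{ch}(B\otimes\mathcal J(D))-\mu_*e^M$. Then $\varepsilon_0=0$ and $\int\varepsilon_n=\rho$. By Hirzebruch–Riemann–Roch, it suffices to bound $|\varepsilon_d\cdot\alpha|$ by $C\Delta$ for $d<n$, where $\alpha$ is the codimension $n-d$ part of $e^T\operatorname{Td}(Y)$.

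Let $\pi:\mathbb F\to Y$ be the complete flag bundle of the tangent bundle, of relative dimension $e$. Then $\pi^*\alpha$ is a polynomial in divisor classes. The $e$-th power of an ample class pushes forward to a positive number. So it is enough to prove
$$|\pi^*\varepsilon_d\cdot\beta|\le C_\beta\Delta\quad\text{for all products }\beta=H_1\cdots H_{n+e-d}\text{ of very ample classes on }\mathbb F .$$

We use induction on $d$. Choose $H'$ very ample with $H'-K_{\mathbb F}-\sum H_i$ ample, and put $A'=(d^2+d+1)H'$. This choice does not involve $B$ or $D$.

Given $B$ and $D$, let $W$ be a general complete intersection of class $\beta$. Then $A'|_W$ is large. By (F2), $\mathcal J(D)\mathcal O_W=\mathcal J(D|_W)$. The equations of $W$ form a regular sequence on $\pi^*(\mathcal O_Y/\mathcal J(D))$, so Chern characters commute with this restriction. Proposition 3.1, applied to $(\pi^*B+A')|_W$ and $D|_W$, gives
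$$0\le d!\sum_{i=1}^d\frac{\pi^*\varepsilon_i\cdot(A')^{d-i}\cdot\beta}{(d-i)!}\le\sum_{i=1}^d\binom di(N^i-M^i)\cdot\pi_*\big((A')^{d-i}\cdot\beta\big).$$
The right side is at most $C\Delta$ by (F5). The middle terms with $i<d$ are $O(\Delta)$ by induction. Hence so is the term $i=d$. ∎

We now pass to psh metrics. Fix a model $Y$ and a large $A$ on it. Put
$$N_k=kL+2A-\operatorname{div}\mathcal I_Y(k\varphi),\qquad \Delta_k=\sum_{i=1}^{n-1}\big(N_k^i-(kP+2A)^i\big)\cdot A^{n-i}.$$
Apply Proposition 3.2 with $B=kL+2A$, twist $T-2A$, and $D=cE_j$, where $E_j$ is the standard regularization on $Y$. Let $j\to\infty$ and then $c\downarrow k$. By Lemma 2.2,
$$\chi\big(Y,(T+kL)\otimes\mathcal I_Y(k\varphi)\big)=\int e^{T+kP}\operatorname{Td}(Y)+\rho_k+O(\Delta_k), \tag{3.4}$$
$$0\le n!\,\rho_k\le N_k^n-(kP+2A)^n. \tag{3.5}$$
Here $\rho_k$ is independent of $T$, and the implied constant is independent of $\varphi$ and $k$.

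Since $N_k\le kL+2A$, we have $\Delta_k=O(k^{n-1})$ uniformly in $\varphi$. For fixed $\varphi$, the classes $N_k/k$ are the nef classes of a regularization. Lemma 2.1 then gives
$$\Delta_k=o(k^{n-1}),\qquad\rho_k=o(k^n). \tag{3.6}$$
If $T-K_Y$ is ample, the left side of (3.4) equals $h^0$, by Nadel vanishing. Comparison with (1.1) confirms that $P^n=\operatorname{vol}(\varphi)$.

## 4. Proofs of Theorems A and B

Throughout this section $P^n>0$.

**Proof of Theorem A(1).** Take $Y=X$, and $H$ very ample with $T+H-K_X$ ample. By (2.1) and (3.4),
$$h_k(T)\ge2h_k(T+H)-h_k(T+2H)\ge\frac{P^n}{n!}k^n+\rho_k-Ck^{n-1}.$$
Since $\rho_k\ge0$, the claim follows. ∎

On a model $Y$, put $\bar\rho_k=(n-1)!\,\rho_k/k^{n-1}$.

**Lemma 4.1.** *For every line bundle $T$ on $Y$, with sections counted on $Y$,*
$$h_k(T)=\frac{P^n}{n!}k^n+\frac{k^{n-1}}{(n-1)!}\Big(\big(T-\tfrac12K_Y\big)\cdot P^{n-1}+\bar\rho_k+o(1)\Big).$$

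*Proof.* If $T-K_Y$ is ample, this follows from (3.4) and (3.6). In general, choose $H$ very ample with $T+H-K_Y$ ample. We must show that
$$h_k(T+H)-h_k(T)=\frac{k^{n-1}}{(n-1)!}\big(H\cdot P^{n-1}+o(1)\big).$$
The upper bound follows from (2.1).

For the lower bound, recall that a potential of positive mass dominates the potential of a Kähler current [DX2, Proposition 3.6]. Apply this on $Y$ to the $\mathcal I$-model envelope of $\varphi$. We get a metric $\psi$ whose curvature is a Kähler current, with $\nu_F(\psi)\ge\nu_F(\varphi)$ for all $F$. For $0<s<1$, put $\varphi_s=(1-s)\varphi+s\psi$. Then $\mathcal I(k\varphi_s)\subset\mathcal I(k\varphi)$, so Lemma 2.4 gives
$$h_k(T+H,\varphi)-h_k(T,\varphi)\ge h_k(T+H,\varphi_s)-h_k(T,\varphi_s).$$
For large $k$, Nadel vanishing applies to both terms on the right. By (3.4), (3.6) and Lemma 2.1, the right side is at least $\frac{k^{n-1}}{(n-1)!}\big((1-s)^{n-1}H\cdot P^{n-1}-o(1)\big)$. Let $s\to0$. ∎

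By the change of variables formula, sections on $X$ with twist $T$ correspond to sections on $Y$ with twist $T+K_{Y/X}$. Hence, for every model $Y$,
$$R_k=\big(T-\tfrac12K_X\big)\cdot P^{n-1}+\tfrac12K_{Y/X}\cdot P^{n-1}+\bar\rho_k+o(1). \tag{4.1}$$
We now bound $\bar\rho_k$ from both sides. The two bounds meet as $Y$ grows.

**Lemma 4.2.** *If $\operatorname{Ent}(\varphi)<\infty$, then $\bar\rho_k\le S_k+2\eta_Y+O(1/k)$.*

*Proof.* By (F1), the divisor $G=kE_j-\operatorname{div}\mathcal I_Y(k\varphi)$ satisfies the hypotheses of Lemma 2.3 with $g_F=\{k\nu_F\}$. Letting $j\to\infty$ gives
$$N_k\cdot P^{n-1}\le kP^n+2A\cdot P^{n-1}+S_k+2\eta_Y. \tag{4.2}$$
By (F3), $N_k^n\le(N_k\cdot P^{n-1})^n/(P^n)^{n-1}$. Insert this in (3.5) and expand in $k$, using $S_k\le\sigma$. ∎

**Lemma 4.3.** *Let $F_1,\dots,F_s$ be smooth disjoint prime divisors on $Y$, and put $\nu_i=\nu_{F_i}$. Then*
$$\bar\rho_k\ge\sum_i\Big(m(F_i)-(1-\{k\nu_i\})\,F_i\cdot P^{n-1}\Big)-o(1).$$

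*Proof.* *Step 1: an adapted regularization.* By Siu's decomposition, removing the divisorial parts $\nu_iF_i$ from $\varphi$ leaves a psh metric $\varphi'$ on the $\mathbb R$-line bundle $L-\sum\nu_iF_i$. Put
$$G_j=2^{-j}\operatorname{div}\mathcal I_Y(2^j\varphi'),\qquad E_j=\sum\nu_iF_i+G_j .$$
This is a regularization with $\epsilon_j=2^{-j}$. For nefness, apply Nadel vanishing and regularity to $2^jL-\sum\lfloor2^j\nu_i\rfloor F_i$, twisted by a fixed sufficiently ample bundle. We have $\operatorname{ord}_{F_i}G_j=0$, and the $G_j$ increase by subadditivity of multiplier ideals.

*Step 2.* Let $F=F_i$, and let $Z$ be a model over $Y$ carrying $E_j$. We claim that
$$F_Z\cdot P_j^{n-1}\ge m(F). \tag{4.3}$$
For $t>0$, the number $\operatorname{vol}(P_j-tF_Z)$ is unchanged when $Z$ is replaced by a higher model. So, given $l\ge j$, we may compute it on a model that also carries $E_l$.

The class $P_j-P_l$ is the sum of a nef class and an effective divisor not containing $F_Z$. Multiplication by a section not vanishing along $F_Z$ is injective on sections modulo those vanishing to a given order along $F_Z$. By rational approximation and continuity of the volume, this gives
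$$P_j^n-\operatorname{vol}(P_j-tF_Z)\ge P_l^n-\operatorname{vol}(P_l-tF_Z).$$
For $t\,m(F)<P^n$, (F3) shows that the right side is at least
$$P_l^n-\frac{(P_l\cdot P^{n-1}-t\,m(F))^n}{(P^n)^{n-1}} .$$
As $l\to\infty$, this tends to $nt\,m(F)+O(t^2)$. By (F4), the left side is at most $nt\,F_Z\cdot P_j^{n-1}+O(t^2)$. This proves (4.3).

*Step 3: adjunction.* Put $b_i=\lfloor k\nu_i\rfloor$. Take $c>k$ close to $k$ and $j$ large, so that $\lfloor c\nu_i\rfloor=b_i$ and $\mathcal J(cE_j)=\mathcal I_Y(k\varphi)$. Set
$$B=kL+H,\qquad D'=cG_j+\sum(b_i+1)F_i .$$
The classes $B-D'$ and $B-\sum b_iF_i-cG_j$ differ from $cP_j+H$ by classes in a fixed bounded subset of $N^1(Y)_{\mathbb R}$. We may thus fix $H$, independently of $k,c,j$, so ample that Nadel vanishing and Proposition 3.2 apply below, both on $Y$ and on each $F_i$.

The adjoint ideal $\operatorname{Adj}(cG_j)$, twisted by $-\sum b_iF_i$, lies in $\mathcal I_Y(k\varphi)$. Hence (F2) gives
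$$h_k(H)\ge\chi\big(Y,B\otimes\mathcal J(D')\big)+\sum_i\chi\big(F_i,(B-b_iF_i)\otimes\mathcal J(cG_j|_{F_i})\big).$$
Apply Proposition 3.2 to each term, using only $\rho\ge0$. Then let $j\to\infty$ and $c\downarrow k$.

On $F_i$, the error $\Delta$ and the lower-order terms are $O(k^{n-2})$, uniformly in $j$ and $c$. By (4.3), this term contributes at least $\frac{k^{n-1}}{(n-1)!}m(F_i)-O(k^{n-2})$. If $n=1$, it simply equals $1=m(F_i)$.

On $Y$, the intersection numbers of $B-D'$ tend to those of $kP+H-\sum(1-\{k\nu_i\})F_i$. Also $B-\operatorname{div}\mathcal J(D')\le N_k+H$. By (3.6), the error $\Delta$ is therefore $o(k^{n-1})$ in the limit. So the first term contributes at least
$$\frac{P^n}{n!}k^n+\frac{k^{n-1}}{(n-1)!}\Big(H-\tfrac12K_Y-\sum(1-\{k\nu_i\})F_i\Big)\cdot P^{n-1}-o(k^{n-1}).$$
Compare the total with Lemma 4.1 for $T=H$. ∎

**Proof of Theorem A(2) and (3).** Take distinct prime divisors $F_1,\dots,F_s$ over $X$. They are smooth and disjoint on a cofinal family of models. Letting $Y$ grow in (4.1) and Lemma 4.3 gives
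$$\liminf_{k\to\infty}\Big(R_k-\sum_i\{k\nu_i\}m(F_i)\Big)\ge\big(T-\tfrac12K_X\big)\cdot P^{n-1}+\frac\kappa2. \tag{4.4}$$

If $\operatorname{Ent}(\varphi)<\infty$, finite partial sums approximate $S_k$ uniformly in $k$. So (4.4) gives the lower bound in (2). The upper bound follows from (4.1) and Lemma 4.2, since $\eta_Y\to0$.

If $\kappa=\infty$, then (4.4) gives $R_k\to\infty$. Suppose instead that $\kappa<\infty=\sigma$. The divisors exceptional over $X$ satisfy $\sum m(F)\le\kappa$, and only finitely many $F\subset X$ have $\nu_F\ge1$. Thus $\sum_{0<\nu_F<1}m(F)=\infty$. For $0<\nu<1$, the Cesàro limit of $\{k\nu\}$ is at least $1/4$. Now (3) follows from (4.4). ∎

**Proof of Theorem B.** Let $\varphi$ have minimal singularities. Then $h_k(0)=h^0(X,kL)$ and $P^n=\operatorname{vol}(L)$. For any class $\alpha$ on a model, (F4) applied to $P_j$ gives in the limit
$$\operatorname{vol}(L+t\alpha)\ge\operatorname{vol}(L)+nt\,\alpha\cdot P^{n-1}-Ct^2,\qquad|t|\le1 .$$
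The volume is differentiable at $L$, with derivative $n\langle L^{n-1}\rangle$ [BFJ2, Theorem A]. So $P^{n-1}=\langle L^{n-1}\rangle$ on every model.

Adding a small multiple of an exceptional divisor does not change the volume. Nor does subtracting a small multiple of a divisor $F\subset X$ with $\nu_F>0$. Thus $P^{n-1}$ vanishes on all these divisors, and $\operatorname{Ent}(\varphi)=0$. Lemma 4.2, with $Y=X$, gives $\rho_k=O(k^{n-2})$.

Write $A=(n^2+n+1)H$. Choose an integer $c>0$ and a nonzero section $s$ of $cL-H$, and put $c'=2(n^2+n+1)c$. Multiplication by a power of $s$ sends sections of $kL+2A$ to sections of $(k+c')L$. The latter vanish along $(k+c')E_j$. Since $N_k$ is globally generated, it follows that $N_k\le(k+c')P_j$ for all $j$. Hence $\Delta_k=O(k^{n-2})$. By (3.4), for $T=H$ and $T=2H$,
$$h_k(T)=\frac{P^n}{n!}k^n+\frac{(T-K_X/2)\cdot P^{n-1}}{(n-1)!}k^{n-1}+O(k^{n-2}).$$

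Finally, $|s|^2e^{-c\varphi}$ is locally bounded, because $H$ is globally generated. So $s\,\mathcal I((k-c)\varphi)\subset\mathcal I(k\varphi)$. Multiplying by $s$ and restricting to a general member of $|H|$ gives the first inequality below. The second is (2.1):
$$h_{k-c}(2H)-h_{k-c}(H)\le h_k(H)-h_k(0)\le h_k(2H)-h_k(H).$$
Both outer terms equal $\frac{k^{n-1}}{(n-1)!}H\cdot P^{n-1}+O(k^{n-2})$, and the theorem follows. ∎

**Remark 4.4.** Irrational examples of the type in [CS] agree with Theorem B. Over an abelian surface, let $X=\mathbb P(A_0\oplus A_1)$ and $L=\mathcal O(1)$, with $A_0$ ample and $A_1$ not nef. Then
$$h^0(kL)=\sum_{0\le i<\lambda k}\tfrac12\big((k-i)A_0+iA_1\big)^2+O(k),$$
where the nef threshold $\lambda$ may be irrational. The summand vanishes at $i=\lambda k$. So $\{\lambda k\}$ affects only the $O(k)$ term, and the coefficient of $k^2$ is the constant $A_0^2/4$.

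## 5. Proof of Theorem C

Now $L$ is ample, and we identify metrics with $\omega$-psh functions. Put $\delta(\psi)=V-\operatorname{vol}(\psi)$. We use (3.4) on $Y=X$, with $2A=\ell L$ for a fixed integer $\ell$. We take standard regularizations, written $P_j=(1+\epsilon_j)L-E_j$.

The plan is to integrate Theorem A in $\tau$. This requires uniform control both as $\tau\to-\infty$ and as $\tau\to0$, where the volume may tend to zero.

### Four lemmas

**Lemma 5.1.** *Let $G_j$ be Cartier b-divisors with nonnegative coefficients along the prime divisors of $X$. Suppose $\epsilon_j\to0$ and $\liminf\operatorname{vol}((1+\epsilon_j)L-G_j)\ge w>0$. Then some $u\in\mathrm{PSH}(X,\omega)$ has $\operatorname{vol}(u)\ge w$ and $\nu_F(u)\ge\liminf\operatorname{ord}_FG_j$ for all $F$.*

*Proof.* A current with minimal singularities in $(1+\epsilon_j)L-G_j$ has mass equal to the volume of that class [BEGZ]. Add $[G_j]$, push forward to $X$, and divide by $1+\epsilon_j$. This gives $u_j\in\mathrm{PSH}(X,\omega)$, normalized by $\sup u_j=0$, with mass at least $w-o(1)$ and $(1+\epsilon_j)\nu_F(u_j)\ge\operatorname{ord}_FG_j$.

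Let $v_j$ be the model envelope of $(\sup_{l\ge j}u_l)^*$. Its mass is at least $w$, by monotonicity [WN]. Also $\nu_F(v_j)=\inf_{l\ge j}\nu_F(u_l)$ [DX1, Lemma 3.14]. Masses converge along decreasing sequences of model potentials with mass bounded away from zero [DDL, Proposition 4.8]. So $u=\lim v_j$ has the required properties. ∎

**Lemma 5.2.** *There is $k_0$ such that, uniformly in $k\ge k_0$ and $\psi\in\mathrm{PSH}(X,\omega)$,*
$$h_k(T,\psi)-h_k(T,0)=-\frac{\delta(\psi)}{n!}k^n+\rho_k(\psi)+O\big(k^{n-1}\delta(\psi)\big).$$

*Proof.* Write $\delta=\delta(\psi)$, and denote the left side by $c_k(T,\psi)$. We have $P^n\le P^i\cdot L^{n-i}\le V$ and $N_k\le(k+\ell)L$. Hence $\Delta_k=O(k^{n-1}\delta)$, and $(L^i-P^i)\cdot\beta=O(\delta)$ by (F5). Thus (3.4) proves the statement for Euler characteristics, and so whenever Nadel vanishing applies.

In particular it holds for $T+H$, where $H$ is very ample and $T+H-K_X$ is ample. Lemma 2.4 gives $c_k(T,\psi)\ge c_k(T+H,\psi)$, which is the lower bound. Trivially $c_k(T,\psi)\le c_k(T+H,\psi)+O(k^{n-1})$. This gives the upper bound when $\delta\ge2^{-n-1}V$.

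Suppose $\delta<2^{-n-1}V$, and put $L_j=(1+\epsilon_j)L$. Lemma 2.4, applied to large multiples, gives
$$L_j^n-\operatorname{vol}(L_j-2E_j)\le(2L_j)^n-(2L_j-2E_j)^n\longrightarrow2^n\delta .$$
Lemma 5.1 yields $u$ with $\nu_F(u)\ge2\nu_F(\psi)$ for all $F$ and $\delta(u)\le2^n\delta$. Put $\psi'=u/2$. Then $\mathcal I(k\psi')\subset\mathcal I(k\psi)$, $\delta(\psi')\le2^n\delta$ and $\omega_{\psi'}\ge\omega/2$. For $k\ge k_0$, Nadel vanishing applies to $\psi'$ with twist $T$. By Lemma 2.4,
$$c_k(T,\psi)\le c_k(T+H,\psi)+c_k(T,\psi')-c_k(T+H,\psi').$$
The last difference is $O(k^{n-1}\delta)$, because $\rho_k(\psi')$ does not depend on the twist. ∎

For $t>0$, define
$$\psi^t=\sup\{u\in\mathrm{PSH}(X,\omega):u\le0,\ \nu_F(u)\ge\nu_F(\psi)-t\,a_X(F)\text{ for all }F\}.$$
By [DX1, Lemma 3.14], the regularized supremum is itself a competitor. So $\psi^t$ is an $\mathcal I$-model potential.

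**Lemma 5.3.** *Suppose $y=\operatorname{vol}(\psi)^{1/n}>0$. Then*
$$\big(\operatorname{vol}(\psi^t)^{1/n}-y\big)y^{n-1}\le t\operatorname{Ent}(\psi),\qquad \lim_{t\downarrow0}\frac{\operatorname{vol}(\psi^t)-\operatorname{vol}(\psi)}t=n\operatorname{Ent}(\psi).$$

*Proof.* For the inequality we may assume $\operatorname{Ent}(\psi)<\infty$. Let $E_j$ and $E'_j$ regularize $\psi$ and $\psi^t$. For any model $Y$, the divisor $(E_j-E'_j)/(t+\epsilon_j)-K_{Y/X}$ has order at most $a_Y(F)$ along every $F$. Its order is at most $0$ if $\nu_F(\psi)=0$. Apply Lemma 2.3 and let $Y$ grow. This gives
$$(P'_j-P_j)\cdot P^{n-1}\le(t+\epsilon_j)(\kappa+\sigma).$$
The inequality follows from (F3) and Lemma 2.1. It also gives the upper bound for the limit.

For the lower bound, take smooth disjoint divisors $F_i\subset Y$ with $\nu_{F_i}(\psi)>0$, and put $G=K_{Y/X}+\sum F_i$. The pair $(Y,\sum F_i)$ is log canonical, so $\operatorname{ord}_FG\le a_X(F)$ for all $F$. For small $t$ and large $j$, Lemma 5.1 applies to $E_j-tG$. With (F4), it gives
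$$\operatorname{vol}(\psi^t)\ge P^n+nt\,G\cdot P^{n-1}-Ct^2 .$$
The supremum of $G\cdot P^{n-1}$ over all such choices is at least $\kappa+\sigma$. ∎

**Lemma 5.4.** *On $(-\infty,0)$, let $y>0$ be concave and nonincreasing, and let $g\ge0$ be integrable. Let $x_t$ be nonincreasing functions with $y\le x_t\le C$ and $(x_t-y)y^{n-1}\le tg$. Then for every $s>0$ we have $(x_t^n-y^n)/t\le C_sg$ on $(-\infty,-s]$, and*
$$\limsup_{t\downarrow0}\int_{-s}^0\frac{x_t^n-y^n}t\,d\tau\le C_n\int_{-2s}^0g\,d\tau .$$

*Proof.* The first claim holds because $y\ge y(-s)$ on $(-\infty,-s]$. For the second, let $\mathcal B=\{\tau\in(-s,0):x_t(\tau)>2y(\tau)\}$. On the rest of $(-s,0)$ we have $x_t^n-y^n\le n2^{n-1}tg$.

Let $\tau\in\mathcal B$. On $[3\tau/2,\tau]$ we have $x_t>2y(\tau)$, and concavity gives $y(\tau)\le y\le\frac32y(\tau)$. Integrating the hypothesis over this interval gives
$$|\tau|\,y(\tau)^n\le4t\int_{-2s}^0g .$$
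By continuity this also holds at $\tau_1=\inf\mathcal B$. Hence $\tau_1>-s$ for small $t$. Monotonicity then gives $x_t\le2y(\tau_1)$ on $[\tau_1,0)$. So $\int_{\mathcal B}x_t^n\le2^{n+2}t\int_{-2s}^0g$. ∎

### Integration along the ray

For $\tau<0$ write $\psi_\tau=\hat r_\tau$, and mark its invariants with the subscript $\tau$. Integrals in $\tau$ are over $(-\infty,0)$ unless indicated. By [DX1, Theorem 3.7 and Lemma 3.9], the curve $\psi_\tau$ is concave and nonincreasing, has positive mass, and increases to $0$ almost everywhere as $\tau\to-\infty$. By [DX1, Proposition 3.13 and Theorem 3.15] and [BBJ, §6],
$$U(c\operatorname{ord}_F)=\sup_{\tau<0}\big(\tau-c\,\nu_F(\psi_\tau)\big),\qquad \mathbf E(U)=-\frac1V\int\delta_\tau\,d\tau>-\infty. \tag{5.1}$$
Every finite energy non-Archimedean potential with supremum $0$ arises from such a ray [BBJ, Theorem 6.6].

The function $\tau\mapsto\nu_F(\psi_\tau)$ is convex and nondecreasing, and tends to $0$ at $-\infty$. Legendre duality therefore gives
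$$\nu_F(\psi_\tau)=\sup_{c\in\mathbb Q_{>0}}\frac{\tau-U(c\operatorname{ord}_F)}c. \tag{5.2}$$
Where this function is positive, it is locally bi-Lipschitz. A change of variables and the Riemann–Lebesgue lemma give, for integrable $w$,
$$\int\{k\nu_F(\psi_\tau)\}\,w(\tau)\,d\tau\longrightarrow\frac12\int_{\nu_F(\psi_\tau)>0}w(\tau)\,d\tau. \tag{5.3}$$

We next check measurability. By the concavity in Lemma 2.1, $\alpha\cdot P_\tau^{n-1}$ is continuous in $\tau$ for every divisor class $\alpha$ on a model. So $m_\tau(F)$ is bounded and upper semicontinuous, and $\kappa_\tau$ is lower semicontinuous. By the Lindelöf property, there is a sequence of models $Y_i$ with $\kappa_\tau=\sup_iK_{Y_i/X}\cdot P_\tau^{n-1}$ for all $\tau$.

If $\kappa_\tau<\infty$ and $F$ is exceptional over every $Y_i$, then $m_\tau(F)\le\inf_i\eta_{Y_i}=0$. Only countably many divisors on the $Y_i$ have $\nu_F(\psi_\tau)>0$ for some $\tau$. Thus, wherever $\kappa_\tau<\infty$, the sums $\sigma_\tau$ and $S_k(\tau)$ run over one fixed countable set. In particular $\operatorname{Ent}_\tau$ is measurable.

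Put $f_k(\tau)=R_k(\psi_\tau)-R_k(0)$. We claim that
$$\int f_k\,d\tau\longrightarrow\int\Big(\big(T-\tfrac12K_X\big)\cdot(P_\tau^{n-1}-L^{n-1})+\tfrac12\operatorname{Ent}_\tau\Big)d\tau. \tag{5.4}$$
The first summand on the right is $O(\delta_\tau)$, hence integrable. By Lemma 5.2,
$$f_k=\bar\rho_k(\psi_\tau)+O(\delta_\tau)\ge-C\delta_\tau. \tag{5.5}$$

*Lower bound in (5.4).* Fix $b>0$ and finitely many divisors $F_i$. Apply Fatou's lemma to
$$f_k-\mathbf 1_{(-b,0)}\sum_i\{k\nu_{F_i}(\psi_\tau)\}\,m_\tau(F_i),$$
using (4.4) and (5.5). Evaluate the integral of the subtracted sum by (5.3). Then let $b\to\infty$ and exhaust the countable set of divisors. This gives the lower bound, also when the right side of (5.4) is infinite.

*Upper bound in (5.4).* We may assume $\int\operatorname{Ent}_\tau\,d\tau<\infty$. Put
$$t=\frac1{k+\ell},\qquad y=(P_\tau^n)^{1/n},\qquad x_t=t\,\big(N_k(\psi_\tau)^n\big)^{1/n},\qquad g=\ell\delta_\tau+2\operatorname{Ent}_\tau .$$
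We have $(kP_\tau+\ell L)^n\ge(k+\ell)^ny^n$. So (3.5) gives $y\le x_t\le V^{1/n}$ and $\bar\rho_k\le C(x_t^n-y^n)/t$. By (4.2) on $Y=X$ and (F3), we have $(x_t-y)y^{n-1}\le tg$. Thus Lemma 5.4 applies.

With (5.5), it shows that $|f_k|\le C_sg$ on $(-\infty,-s]$, and that $\limsup_k\int_{-s}^0|f_k|\to0$ as $s\to0$. Also $0\le S_k\le\sigma_\tau$. So we may integrate the pointwise limit of $f_k-S_k$ given by Theorem A(2). Finally, $\int S_k\to\frac12\int\sigma_\tau$, by (5.3) and dominated convergence in the sum over $F$. This proves (5.4).

### Identification of the terms

*Twisted energies.* Let $\alpha$ be an ample line bundle and $b\in\mathbb N$. Then $U$ also has finite energy for $L+b\alpha$ [BJ1]. By (5.2), the Legendre transform of its ray in that class has the same numbers $\nu_F$ as $\psi_\tau$. Applying (5.1) to $L+b\alpha$ gives
$$\frac{(L+b\alpha,U)^{n+1}}{n+1}=\int\big((P_\tau+b\alpha)^n-(L+b\alpha)^n\big)\,d\tau .$$
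Both sides are polynomials in $b$. Comparing linear terms gives, for ample $\alpha$ and hence for all $\alpha$ (compare [X1]),
$$\mathbf E^\alpha(U)=\frac nV\int\alpha\cdot(P_\tau^{n-1}-L^{n-1})\,d\tau. \tag{5.6}$$

*Entropy.* Let $U_t$ be the largest non-Archimedean psh function below $U+ta_X$. This inequality can be tested on divisorial valuations, by retraction to dual complexes [BJ1, Appendix A]. Darvas and Zhang [DZ2, Theorem 1.4] proved that
$$\lim_{t\downarrow0}\frac{\mathbf E(U_t)-\mathbf E(U)}t=\mathbf H(U).$$

We have $\sup U_t=0$. By (5.2), the Legendre transform of the ray of $U_t$ is at most $(\psi_\tau)^t$. Conversely, $\tau\mapsto(\psi_\tau)^t$ is a concave, nonincreasing, left-continuous curve of $\mathcal I$-model potentials lying above $\psi_\tau$. Extend it by its limit at $\tau=0$ and by $-\infty$ for $\tau>0$. It then defines a finite energy ray [DX1, Theorem 3.7]. By (5.1), the potential of this ray is at most $U+ta_X$, hence at most $U_t$. Therefore
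$$\mathbf E(U_t)-\mathbf E(U)=\frac1V\int\big(\operatorname{vol}((\psi_\tau)^t)-\operatorname{vol}(\psi_\tau)\big)\,d\tau .$$
Divide by $t$ and apply Lemma 5.3. To pass to the limit, use Fatou's lemma if $\int\operatorname{Ent}_\tau=\infty$, and Lemma 5.4 with $g=\operatorname{Ent}_\tau$ otherwise. We obtain
$$\mathbf H(U)=\frac nV\int\operatorname{Ent}_\tau\,d\tau. \tag{5.7}$$

*Conclusion.* By the definition of $f_k$,
$$\mathcal L_k^T(r)=\frac{Vk^n/n!}{h^0(X,T+kL)}\Big(\mathbf E(U)+\frac n{kV}\int f_k\,d\tau\Big).$$
By Riemann–Roch, the first factor equals $1-\frac n{kV}(T-\frac12K_X)\cdot L^{n-1}+O(k^{-2})$. Together with (5.5), this gives the uniform bound $\mathcal L_k^T(r)\ge(1+C/k)\mathbf E(U)$. By (5.4), (5.6) and (5.7),
$$k\big(\mathcal L_k^T(r)-\mathbf E(U)\big)\longrightarrow\mathbf J^{T-K_X/2}(U)+\tfrac12\mathbf H(U)=\tfrac12\mathbf M(U)+\mathbf J^{T-K_X}(U).$$
This proves Theorem C. ∎

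## References

- [Ar] D. Arapura, *Frobenius amplitude and strong vanishing theorems for vector bundles*, Duke Math. J. 121 (2004).
- [BBJ] R. Berman, S. Boucksom, M. Jonsson, *A variational approach to the Yau–Tian–Donaldson conjecture*, J. Amer. Math. Soc. 34 (2021).
- [BEGZ] S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, *Monge–Ampère equations in big cohomology classes*, Acta Math. 205 (2010).
- [BFJ1] S. Boucksom, C. Favre, M. Jonsson, *Valuations and plurisubharmonic singularities*, Publ. RIMS 44 (2008).
- [BFJ2] S. Boucksom, C. Favre, M. Jonsson, *Differentiability of volumes of divisors and a problem of Teissier*, J. Algebraic Geom. 18 (2009).
- [BJ1] S. Boucksom, M. Jonsson, *Global pluripotential theory over a trivially valued field*, Ann. Fac. Sci. Toulouse 31 (2022).
- [BJ2] S. Boucksom, M. Jonsson, *From complex to non-Archimedean geometry: an approach to the YTD conjecture*, arXiv:2602.10800.
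- [CS] S. D. Cutkosky, V. Srinivas, *On a problem of Zariski on dimensions of linear systems*, Ann. of Math. 137 (1993).
- [DDL] T. Darvas, E. Di Nezza, C. H. Lu, *The metric geometry of singularity types*, J. Reine Angew. Math. 771 (2021).
- [DF] N.-B. Dang, C. Favre, *Intersection theory of nef b-divisor classes*, Compos. Math. 158 (2022).
- [DX1] T. Darvas, M. Xia, *The closures of test configurations and algebraic singularity types*, Adv. Math. 397 (2022).
- [DX2] T. Darvas, M. Xia, *The volume of pseudoeffective line bundles and partial equilibrium*, Geom. Topol. 28 (2024); arXiv:2112.03827.
- [DZ1] T. Darvas, K. Zhang, *A YTD correspondence for constant scalar curvature metrics*, preprint (2025).
- [DZ2] T. Darvas, K. Zhang, *Understanding entropy using Aubin–Yau deformations*, arXiv:2610.21198.
- [GZ] Q. Guan, X. Zhou, *A proof of Demailly's strong openness conjecture*, Ann. of Math. 182 (2015).
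- [HY] N. Hara, K. Yoshida, *A generalization of tight closure and multiplier ideals*, Trans. Amer. Math. Soc. 355 (2003).
- [La] R. Lazarsfeld, *Positivity in Algebraic Geometry I, II*, Springer, 2004.
- [Li1] C. Li, *Geodesic rays and stability in the cscK problem*, Ann. Sci. Éc. Norm. Supér. 55 (2022).
- [Li2] C. Li, *K-stability and Fujita approximation*, arXiv:2102.09457.
- [Tr] A. Trusiani, *A solution to the Yau–Tian–Donaldson conjecture through special Fujita approximations*, arXiv:2605.30063.
- [WN] D. Witt Nyström, *Monotonicity of non-pluripolar Monge–Ampère masses*, Indiana Univ. Math. J. 68 (2019).
- [X1] M. Xia, *Pluripotential-theoretic stability thresholds*, arXiv:2012.12039.
- [X2] M. Xia, *Singularities in global pluripotential theory*, arXiv:2611.33697.
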